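# Sharp bounds for large Bernoulli sections of $\ell_1^N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $N\times n$ random sign matrix with $N=(1+\delta)n$. We show that the best constant in the short Khinchine inequality $N^{-1}\|Ax\|_1\ge c(\delta)|x|$ is asymptotically $\delta/\sqrt{8\log(1/\delta)}$ as $\delta\to0$, and that the section $\operatorname{Im}A$ of $\ell_1^N$ has distortion asymptotically $\sqrt{2\log(1/\delta)/\delta}$. The best previous bounds were $c\delta^2$ and $C\delta^{-2}$. The exact constants hold for symmetric subgaussian entries once $N-n$ exceeds a power of $\log N$. Bounds of optimal order hold for all subgaussian entries and all $N\ge n$.

## 1. Introduction

Let $A$ be an $N\times n$ matrix, $N\ge n$, whose entries are independent copies of a random variable $\xi$ with mean zero, variance one and subgaussian norm $\|\xi\|_{\psi_2}\le K$. The main example is a random sign. Write $|\cdot|$ for the Euclidean norm and put
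$$d=N-n+1,\qquad \delta=d/N,\qquad L=\log(e/\delta).$$
When $1\ll d\ll N$, this $\delta$ agrees to first order with the one defined by $N=(1+\delta)n$. We study
$$\alpha(A)=\min_{|x|=1}\|Ax\|_1,\qquad \rho(A)=\max\{|y|:\ y\in\operatorname{Im}A,\ \|y\|_1\le1\}.$$
Thus $\alpha(A)/N$ is the best lower constant in Khinchine's inequality when one averages only over the rows of $A$. The number $\sqrt N\rho(A)$ is the distortion of the section $\operatorname{Im}A\subset\ell_1^N$. It bounds the Banach–Mazur distance of this section to Euclidean space.

### Previous results

Kashin [Ka] proved that $\ell_1^N$ has sections of codimension $\delta N$ whose distortion depends only on $\delta$. Garnaev and Gluskin [GG] found the optimal order $\sqrt{L/\delta}$, which Gaussian subspaces attain. *Kernels* of sign matrices also attain it; see [MPT].

For sections *spanned* by sign vectors, the known bounds are weaker.

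- Johnson and Schechtman [JS] proved that such sections with bounded distortion exist for every $\delta>0$.
- Litvak, Pajor, Rudelson, Tomczak-Jaegermann and Vershynin [LPRTV] proved $\alpha(A)/N\ge c^{1/\delta}$ for random $A$.
- Artstein-Avidan, Friedland, Milman and Sodin [AFMS] proved $\alpha(A)/N\ge c\delta^{5/2}/\log(1/\delta)$ with probability $1-e^{-c\delta n^{1/6}}$, for $Cn^{-1/6}\log n<\delta<\delta_0$.
- Rudelson [R1] proved $\alpha(A)/N\ge c\delta^2$ with high probability, and hence distortion at most $C\delta^{-2}$. These are the bounds recorded in the survey [RV2] (see also [R2]), and the best that I know of.

Oymak and Tropp [OT] proved universality laws for Euclidean restricted singular values. They observe that $\min_{x\in S}\|Ax\|_1$ is not universal for general sets $S$.

### New results

Throughout, $c,C>0$ depend only on $K$ and may change from line to line.

**Theorem 1 (optimal order).** For all $N\ge n\ge1$ the following hold.

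(a) For every $\varepsilon>0$,
$$\mathbb P\{\alpha(A)\le\varepsilon d/\sqrt L\}\le(C\varepsilon)^d+CN^{-1}e^{-cd}.$$

(b) $\mathbb P\{\rho(A)>C\sqrt{L/d}\}\le CN^{-1}e^{-cd}$.

(c) If $d\ge C\log N$, then $\mathbb P\{\alpha(A)>Cd/\sqrt L\}\le Ce^{-cd}$. With no restriction on $d$,
$$\lim_{t\to\infty}\ \sup_{N\ge n}\ \mathbb P\{\alpha(A)>td/\sqrt L\}=0 .$$

So $\alpha(A)/N$ has order exactly $\delta/\sqrt{\log(e/\delta)}$ in all dimensions, including the square case. Also, the span of random sign vectors attains the Garnaev–Gluskin bound. No subspace of the same dimension has smaller distortion by more than a constant factor.

**Theorem 2 (exact constants).** There is an absolute constant $\kappa\ge2$ with the following property. Let $\xi$ be symmetric, let $N\to\infty$, and suppose that $(\log N)^\kappa\le d=o(N)$. Then
$$\frac{\alpha(A)}N=(1+o_P(1))\frac{\delta}{\sqrt{8\log(1/\delta)}},\qquad \sqrt N\rho(A)=(1+o_P(1))\sqrt{\frac{2\log(1/\delta)}{\delta}}.$$

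Here $o_P(1)$ tends to zero in probability, and $O_P(1)$ will mean bounded in probability. Since Theorem 2 holds along every admissible sequence, it also covers the iterated limit $N\to\infty$, then $\delta\to0$. Some lower bound on $d$ is necessary, because $\rho\le1$. I do not optimize $\kappa$ or the additive error term in Theorem 1(a).

For Theorem 1 we show that the projection onto $(\operatorname{Im}A)^\perp$ has a restricted isometry property of optimal order, although its entries are dependent. We also show that the pseudoinverse of $A$ is much smaller on sparse vectors than its operator norm suggests. For Theorem 2 we solve the Gaussian case and transfer the answer by a Lindeberg argument.

## 2. Quoted results

**(F1)** [RV1] For $\varepsilon>0$, the least singular value satisfies
$$\mathbb P\{s_{\min}(A)\le\varepsilon d/\sqrt N\}\le(C\varepsilon)^d+e^{-cN}.$$

In (F2) and (F3), $X$ is a $k\times p$ matrix of independent copies of $\xi$.

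**(F2)** If $H\ne0$ is a fixed positive semidefinite $p\times p$ matrix, then
$$\mathbb P\{\|XHX^T-(\operatorname{tr}H)\mathrm{Id}\|>\tfrac12\operatorname{tr}H\}\le2\cdot9^k\exp(-c\operatorname{tr}H/\|H\|).$$
This is the Hanson–Wright inequality [RV3], applied to $X^Tz$ for each $z$ in a $1/4$-net of $S^{k-1}$.

**(F3)** If $M$ is a fixed matrix with $p$ columns and $m\ge\max(k,\operatorname{rank}M)$, then
$$\mathbb P\{\|MX^T\|>C\sqrt m\|M\|\}\le e^{-m}.$$
This is the subgaussian tail bound, applied on $1/4$-nets of $S^{k-1}$ and of the unit sphere of $\operatorname{Im}M$.

**(F4)** [GG] If $d<N$, every subspace of $\mathbb R^N$ of codimension at most $d$ contains some $y\ne0$ with $|y|\ge c\min(1,\sqrt{L/d})\|y\|_1$.

**(F5)** [Go] Let $Y$ be a standard Gaussian $q\times p$ matrix, and let $S\subset S^{p-1}$ and $T\subset S^{q-1}$ be nonempty and compact. Put $w(S)=\mathbb E\max_{x\in S}\langle g,x\rangle$, where $g$ is standard Gaussian. Then
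$$\mathbb E\min_{x\in S}\max_{u\in T}\langle Yx,u\rangle\ge w(T)-w(S).$$
The min-max is $1$-Lipschitz in $Y$, so its variance is at most $1$. We also use the standard bounds $\sqrt{p-1}\le w(S^{p-1})\le\sqrt p$ and $\|Y\|\le\sqrt p+\sqrt q+O_P(1)$.

**(F6)** [Si] The singular values of a standard Gaussian $N\times n$ matrix are distributed as those of an $n\times n$ upper bidiagonal matrix with independent entries $a_i\sim\chi_{N-i+1}$ at position $(i,i)$ and $b_i\sim\chi_{n-i}$ at position $(i,i+1)$.

**(F7)** [La] An $N\times n$ matrix, $n\le N$, of independent copies of a centered variable $\zeta$ has expected norm at most $C\sqrt N(\mathbb E\zeta^4)^{1/4}$.

## 3. Estimates on sparse vectors

When $A$ has full rank, put
$$G=(A^TA)^{-1},\qquad A^\dagger=GA^T,\qquad Q=\mathrm{Id}-AA^\dagger .$$
Thus $Q$ is the orthogonal projection onto $(\operatorname{Im}A)^\perp$. A vector is *$k$-sparse* if it has at most $k$ nonzero coordinates.

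**Proposition 3.** There are $c_0>0$ and $C_0\ge3$, depending only on $K$, with the following property. Suppose $N\ge2$, $n\ge N/2$ and $d\ge C_0\log N$. Then $k=\lfloor c_0d/L\rfloor\ge1$, and with probability at least $1-N^{-1}e^{-cd}$ the matrix $A$ has full rank and:

(i) $c\sqrt\delta\,|z|\le|Qz|\le C\sqrt\delta\,|z|$ for all $k$-sparse $z\in\mathbb R^N$;

(ii) $|A^\dagger z|\le C|z|/\sqrt d$ for all $k$-sparse $z\in\mathbb R^N$;

(iii) $\|G_{II}\|\le C/d$ and $\|(A^\dagger)_{IJ}\|\le C/\sqrt N$ for all $I\subset[n]$ and $J\subset[N]$ of size $k$.

*Proof.* Fix $1\le k\le\min(d/2,n)$ and sets $I,J$ of size $k$. The constants below do not depend on $k$. Let $X$ consist of the rows of $A$ in $J$, and $B$ of the other rows. By (F1), outside an event of probability $2e^{-cd}$,
$$s_{\min}(B)\ge cd/\sqrt N,\quad\text{so that } H=(B^TB)^{-1}\text{ satisfies }\|H\|\le CN/d^2.\tag{1}$$

Let $I'$ be $I$ or a singleton. Let $B_{I'}$ consist of the columns of $B$ in $I'$, and let $P$ be the projection onto the orthogonal complement of the other columns. Then $P$ is independent of $B_{I'}$. When $B$ has full rank, the Schur complement formula gives
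$$H_{I'I'}=(B_{I'}^TPB_{I'})^{-1},\qquad \operatorname{rank}P=d-1-k+|I'|\in[d/2,d].$$
Apply (F2) conditionally on $P$, for $I'=I$ and for all $n$ singletons. Outside a further event of probability $CN9^ke^{-cd}$,
$$\|H_{II}\|\le C/d,\qquad c/\delta\le\operatorname{tr}H\le C/\delta.\tag{2}$$

Now condition on a matrix $B$ satisfying (1) and (2). Then $\operatorname{tr}H/\|H\|\ge cd$. Put $W=\mathrm{Id}+XHX^T$, and let $M$ consist of the rows of $H$ in $I$. We have
$$\|M\|^2=\|(H^2)_{II}\|\le\|H\|\,\|H_{II}\|\le CN/d^3.$$
By (F2) and (F3), outside an event of probability $C9^ke^{-cd}$,
$$(c/\delta)\,\mathrm{Id}\preceq W\preceq(C/\delta)\,\mathrm{Id},\qquad \|MX^T\|\le C\sqrt N/d.\tag{3}$$

Since $(B^TB+X^TX)HX^T=X^TW$, we have
$$GX^T=HX^TW^{-1},\qquad Q_{JJ}=\mathrm{Id}-XGX^T=W^{-1}.$$
Let $z$ be supported in $J$. Then $|Qz|^2=\langle W^{-1}z_J,z_J\rangle$, so (3) gives (i).

For $x=A^\dagger z$ we have $Ax=z-Qz$. As $z$ vanishes off $J$, it follows that $|Bx|\le|Qz|$. Now (1) and (i) give (ii).

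Finally, $G\preceq H$ and $(A^\dagger)_{IJ}=MX^TW^{-1}$, so (2) and (3) give (iii).

A union bound over $I$ and $J$ gives total failure probability at most $CN9^k(eN/k)^{2k}e^{-cd}$. For $k\le c_0d/L$,
$$k\log(eN/k)\le c_0\big(2+\log(1/c_0)\big)d .$$
Choose $c_0$ small, and then $C_0$ large. Since $L\le3\log N$, this also ensures $k\ge1$. ∎

The next step is the block decomposition used in compressed sensing [CRT].

**Corollary 4.** On the event of Proposition 3, every $y\in\mathbb R^N$ satisfies
$$|y|\le C\big(\delta^{-1/2}|Qy|+\sqrt{L/d}\,\|y\|_1\big),\tag{4}$$
$$|A^\dagger y|\le Cd^{-1/2}\big(|y|+\sqrt{L/d}\,\|y\|_1\big).\tag{5}$$

*Proof.* Write $y=y_0+y_1+\cdots$, where $y_0$ carries the $k$ largest coordinates in absolute value, $y_1$ the next $k$, and so on. Then $|y_l|\le\|y_{l-1}\|_1/\sqrt k$, so
$$\sigma:=\sum_{l\ge1}|y_l|\le C\sqrt{L/d}\,\|y\|_1.$$
By (i), $c\sqrt\delta|y_0|\le|Qy|+C\sqrt\delta\,\sigma$. Since $|y|\le|y_0|+\sigma$, this proves (4). Applying (ii) to each block proves (5). ∎

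## 4. Proof of Theorem 1

By enlarging $C$, we may assume that $N$ is large.

### Parts (a) and (b)

Adding columns can only decrease $\alpha$ and increase $\rho$. If $n<N/2$, we add columns until $n=\lceil N/2\rceil$. This changes $d$ and $L$ by bounded factors and places us in Case 1. So assume $n\ge N/2$.

*Case 1: $d\ge C_0\log N$.* Let $y=Ax$. On the event of Proposition 3, $Qy=0$ and $A^\dagger y=x$. So (4) gives $|y|\le C\sqrt{L/d}\|y\|_1$, and then (5) gives $|x|\le C\sqrt L\|y\|_1/d$. This proves (b). It also proves (a), which is trivial when $C\varepsilon\ge1$.

*Case 2: $d<C_0\log N$.* Here $L$ is comparable to $\log N$, so (b) follows from $\rho\le1$.

For (a), let $m=\lceil2C_0\log N\rceil$ and append $m-d$ independent rows to $A$. Proposition 3 applies to the resulting matrix $\tilde A$, with $m$ in place of $d$. Given $x$, put $\tilde y=(Ax,0)$ and $x'=\tilde A^\dagger\tilde y$. Applying (i) and (ii) to coordinate vectors and summing gives
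$$|x'|\le Cm^{-1/2}\|Ax\|_1,\qquad |A(x-x')|\le|\tilde Q\tilde y|\le C\sqrt{m/N}\,\|Ax\|_1 .$$
If also $s_{\min}(A)>\varepsilon d/\sqrt N$ with $\varepsilon\le1$, then
$$|x|\le C\Big(\frac1{\sqrt m}+\frac{\sqrt m}{\varepsilon d}\Big)\|Ax\|_1\le\frac{C\sqrt L}{\varepsilon d}\|Ax\|_1 .$$
Part (a) follows from (F1) after rescaling $\varepsilon$.

### Part (c) for $d\ge C_0\log N$

Let $M$ be a large integer depending only on $K$, and put $m=Md$. If $m>N/10$, then with probability $1-Ce^{-cN}$ we have $\alpha(A)\le\sqrt N|Ae_1|\le2N\le Cd/\sqrt L$. So assume $m\le N/10$.

Fix $\lfloor n/m\rfloor$ disjoint sets $I$ of $m$ columns each. Let $A_I$ be the corresponding submatrix, and let $Q^I$ be the projection onto the orthogonal complement of the other columns. Apply Corollary 4 to the matrix of the other columns, and (F3) to $Q^IA_I$. With probability $1-Ce^{-cd}$, for all these $I$ and all $y\in\mathbb R^N$,
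$$|y|\le C\sqrt{N/m}\,|Q^Iy|+C\sqrt{L/m}\,\|y\|_1,\qquad\|Q^IA_I\|\le C\sqrt m .\tag{6}$$
The constants in (6) do not depend on $M$.

By (F4) there is $y=Ax\ne0$ with $\|y\|_1\le C\sqrt{d/L}\,|y|$. If $M$ is large, the term containing $\|y\|_1$ in (6) is at most $|y|/2$. Since $Q^Iy=Q^IA_Ix_I$, we obtain $|y|\le C\sqrt N|x_I|$ for every $I$. Summing the squares over $I$ gives $|x|^2\ge c|y|^2/m$. Therefore
$$\alpha(A)\le\|y\|_1/|x|\le Cd/\sqrt L .$$

The remaining assertion of (c) is proved in Section 5.2.

## 5. Gaussian matrices

In this section $\Gamma$ is a standard Gaussian $N\times n$ matrix, and $\delta\to0$. Let $\Sigma$ be the set of $d$-sparse unit vectors in $\mathbb R^N$.

### 5.1. The upper bound for $\alpha$

In this subsection $d$ may stay bounded.

**Lemma 5.** If $Y$ is a standard Gaussian $N\times d$ matrix, then $\min_{|v|=1}\|Yv\|_\infty\ge(1-o_P(1))\sqrt{2L}$.

*Proof.* Fix $\varepsilon\in(0,1)$. The number of coordinates of $g\in\mathbb R^N$ exceeding $(1-\varepsilon)\sqrt{2L}$ is binomial, and the ratio of its mean to $d$ tends to infinity. Hence $w(\Sigma)\ge(1-o(1))\sqrt{2dL}$. Apply (F5) with $S=S^{d-1}$ and $T=\Sigma$, and use $\max_{u\in\Sigma}\langle Yv,u\rangle\le\sqrt d\|Yv\|_\infty$. ∎

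**Lemma 6.** With $s=\sqrt N-\sqrt{n-1}$, we have $s_{\min}(\Gamma)\le s+O_P(\sqrt{d/N})$.

*Proof.* Let $B$ be the bidiagonal matrix of (F6). Put $\ell=\lfloor N/(4\sqrt d)\rfloor$, and for $i\le\ell$ put $r_i=(a_i-s)/b_i-1$. Uniformly in $i\le\ell$,
$$\sqrt{N-i+1}-\sqrt{n-i}-s=O(d\ell N^{-3/2})=O(\sqrt{d/N}).$$
Recall that $\mathbb E\chi_m^{\pm1}=m^{\pm1/2}(1+O(1/m))$, $\mathbb E(\chi_m-\sqrt m)^8=O(1)$ and $\mathbb E\chi_m^{-8}=O(m^{-4})$. These give
$$\mathbb Er_i=O(\sqrt d/N)=O(1/\ell),\qquad\mathbb Er_i^4=O(N^{-2}).$$
So $\max_i|r_i|=o_P(1)$ and $\sum_ir_i^2=O_P(1)$. The $r_i$ are independent, so Kolmogorov's maximal inequality gives $\max_j|\sum_{i\le j}r_i|=O_P(1)$. Hence the products $p_i=\prod_{j<i}(1+r_j)$ and their reciprocals are $O_P(1)$, uniformly in $i\le\ell$.

Set $x_i=(-1)^ip_i(\ell+1-i)$ for $i\le\ell$, and $x_i=0$ otherwise. Then
$$(Bx)_i=sx_i+(-1)^ip_i(a_i-s)\quad(i\le\ell),\qquad (Bx)_i=0\quad(i>\ell).$$
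Thus $|Bx|\le s|x|+O_P(\sqrt{N\ell})$, while $1/|x|=O_P(\ell^{-3/2})$. It follows that $s_{\min}(B)\le s+O_P(\sqrt N/\ell)$, as claimed. ∎

Let $U=(\operatorname{Im}\Gamma)^\perp$, and let $u\in\operatorname{Im}\Gamma$ be a unit left singular vector for $s_{\min}(\Gamma)$. By rotation invariance, $U\oplus\mathbb Ru$ is distributed as $\operatorname{Im}Y$, with $Y$ as in Lemma 5. We have $\|Y\|\le(1+o_P(1))\sqrt N$, and $|u-u'|\ge1$ for all $u'\in U$. So Lemma 5 gives
$$\operatorname{dist}_{\ell_\infty}(u,U)\ge(1-o_P(1))\sqrt{2L/N}.$$
By duality, this distance equals $\max\{\langle\Gamma x,u\rangle:\|\Gamma x\|_1\le1\}$. Since $|\Gamma^Tu|=s_{\min}(\Gamma)$, it is at most $s_{\min}(\Gamma)/\alpha(\Gamma)$. As $s\sim d/(2\sqrt N)$, Lemma 6 now yields
$$\alpha(\Gamma)\le(1+o_P(1))\frac{d+O_P(\sqrt d)}{\sqrt{8L}}.\tag{7}$$

### 5.2. End of the proof of Theorem 1(c)

By Section 4, it suffices to show that $\alpha(A)=O_P(d/\sqrt L)$ along every sequence with $N\to\infty$ and $d<C_0\log N$. We reduce to a small, nearly Gaussian matrix, following an idea of Tao and Vu [TV].

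Let $k=\lfloor N^{1/20}\rfloor$. Let $X$ consist of the first $k$ rows of $A$, and $B$ of the others. Let the columns of $V$ be an orthonormal basis of $\ker B$, and let $v_j$ be the rows of $V$. Apply Proposition 3(i) to $B^T$. With probability $1-o(1)$,
$$\dim\ker B=k-d+1,\qquad\max_j|v_j|\le C\sqrt{k/N}.$$
Condition on such a $B$. Then $\alpha(A)\le\alpha(XV)$ and $\sum_j|v_j|^3\le Ck^{3/2}N^{-1/2}$.

For $t>0$, the function $f(Z)=\min\{1,(\sqrt L\,\alpha(Z)/d-t)_+\}$ on $k\times(k-d+1)$ matrices is $k$-Lipschitz in the Hilbert–Schmidt norm. Convolve it with Gaussian noise of standard deviation $k^{-3}$ in each entry. This changes $f$ by at most $1/k$, and the third derivatives of the result in unit directions are at most $Ck^7$.

Now replace the entries of $X$ one at a time by standard Gaussians. The first two moments match, so Taylor's formula shows that $\mathbb Ef(XV)$ changes by at most
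$$2/k+Ck^7\cdot k\sum_j|v_j|^3\le2/k+Ck^{19/2}N^{-1/2}=o(1).$$
After the replacement, $XV$ is a standard Gaussian $k\times(k-d+1)$ matrix. As $\log(ek/d)$ is comparable to $L$, (7) shows that its $\alpha$ is $O_P(d/\sqrt L)$. Hence
$$\lim_{t\to\infty}\limsup_{N\to\infty}\mathbb P\{\alpha(A)>(t+1)d/\sqrt L\}=0.$$
This completes the proof of Theorem 1. ∎

### 5.3. Theorem 2 for $\Gamma$

Assume now that $(\log N)^2\le d=o(N)$, and fix $\varepsilon\in(0,1)$. Put $t=\sqrt{2L+2\log L}$. Let $\bar g$ be the standard Gaussian vector $g\in\mathbb R^N$ with each coordinate clipped to $[-t,t]$. Since $\mathbb P\{g_1^2>u\}\le e^{-u/2}$,
$$\mathbb E|g-\bar g|^2\le N\,\mathbb E(g_1^2-t^2)_+\le2Ne^{-t^2/2}\le d/L.\tag{8}$$

**Lower bound for $\alpha$.** Let $T=\{u\in S^{N-1}:\|u\|_\infty\le(1+\varepsilon)t/\sqrt N\}$. By (8) and Gaussian concentration, $|\bar g|\ge\sqrt N/(1+\varepsilon)$ with probability at least $1-e^{-c_\varepsilon N}$. On this event $u=\bar g/|\bar g|$ lies in $T$. Since $\langle g,u\rangle\ge0$, we then have
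$$|g|-\langle g,u\rangle\le\frac{|g|^2-\langle g,u\rangle^2}{|g|}\le\frac{|g-\bar g|^2}{|g|}\le\frac{2|g-\bar g|^2}{\sqrt N}.$$
Off this event, $\max_{u\in T}\langle g,u\rangle\ge0$. Thus $w(T)\ge\sqrt{N-1}-o(d/\sqrt N)$, and (F5) gives
$$\mathbb E\alpha(\Gamma)\ge\frac{\sqrt N}{(1+\varepsilon)t}\big(w(T)-\sqrt n\big)\ge\frac{1-o(1)}{1+\varepsilon}\cdot\frac d{\sqrt{8L}}.$$

Put $Z=\alpha(\Gamma)\sqrt{8L}/d$. As $\varepsilon$ is arbitrary, $\liminf\mathbb EZ\ge1$. By (7), $(Z-1)_+\to0$ in probability. By Theorem 1(c), $\mathbb P\{Z>C\}\le Ce^{-cd}$. Also $\mathbb EZ^2\le8LN^2$, so $\mathbb EZ\mathbf 1_{Z>C}\to0$. Hence $\mathbb E(Z-1)_+\to0$, and therefore
$$\mathbb E(1-Z)_+=\mathbb E(Z-1)_++1-\mathbb EZ\to0 .$$
So $Z\to1$ in probability.

**Upper bound for $\rho$.** The space $\operatorname{Im}\Gamma$ is distributed as $\ker Y^T$, where $Y$ is a standard Gaussian $N\times(d-1)$ matrix. Let
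$$S=\{y\in S^{N-1}:\|y\|_1\le(1-\varepsilon)\sqrt{d/(2L)}\}.$$
For $y\in S$ we have $\langle g,y\rangle\le t\|y\|_1+|g-\bar g|$. So (8) gives $w(S)\le(1-\varepsilon+o(1))\sqrt d$. By (F5), $\min_{y\in S}|Y^Ty|$ has mean at least $(\varepsilon-o(1))\sqrt d$ and variance at most $1$. With probability $1-o(1)$ the kernel therefore misses $S$, and then $\rho\le(1-\varepsilon)^{-1}\sqrt{2L/d}$.

**Lower bound for $\rho$.** By duality,
$$\rho\ge r:=\max\{y_1:y\in\ker Y^T,\ \|y\|_1\le1\}=\min_v\|e_1-Yv\|_\infty .$$
Take a minimizing $v$. The first coordinate gives $1-r\le(1+o_P(1))\sqrt d\,|v|$. Lemma 5, applied to the other $N-1$ rows, gives $r\ge(1-o_P(1))\sqrt{2L}\,|v|$. Since $L/d\to0$, these imply $r\ge(1-o_P(1))\sqrt{2L/d}$.

This proves Theorem 2 for Gaussian matrices.

## 6. Universality

We use Lindeberg's method with a soft maximum, as in [Ch] and [OT], and apply it to entries of an inverse matrix, as in [EYY]. A single entry of $A$ may have a large influence here, so a Taylor expansion alone does not suffice. The following lemma deals with this.

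### 6.1. Replacing one variable

Put $\omega(\beta)=\min(\beta^2,\beta^4)$.

**Lemma 7.** Let $(h_z)$ be a finite family in $C^4[-1,1]$, and let $\beta_z\ge0$ satisfy $|h_z^{(r)}|\le\beta_z^r$ for $1\le r\le4$. Put
$$\Phi(\tau)=\log\sum_ze^{h_z(\tau)},\qquad\pi_z(\tau)=e^{h_z(\tau)-\Phi(\tau)},\qquad m(\tau)=\sum_z\pi_z(\tau)\,\omega(\beta_z).$$
If the probability measures $\nu,\nu'$ on $[-1,1]$ have the same first three moments, then
$$\Big|\int\Phi\,d(\nu-\nu')\Big|\le C\int m\,d(\nu+\nu').$$

*Proof.* Let $S=\{z:\beta_z\le1\}$ and $Z_0=\sum_{z\in S}e^{h_z}$. Put $\Phi_0=\log Z_0$, or $\Phi_0=0$ if $S$ is empty. Let $p=\sum_{z\notin S}\pi_z$, and note that $p\le m$. We treat $\Phi_0$ and $\Psi=\Phi-\Phi_0$ separately.

Suppose $S$ is nonempty, and put $m_0=Z_0^{-1}\sum_{z\in S}\beta_z^4e^{h_z}$. Then $m_0\le1$, so $m\ge(1-p)m_0+p\ge m_0$. By Hölder's inequality, $|Z_0^{(r)}|/Z_0\le Cm_0^{r/4}$ for $r\le4$. Hence $|\Phi_0^{(4)}|\le Cm_0$. For $z\in S$ the function $h_z$ varies by at most $2$, so $\sup m_0\le e^4\inf m_0$. Taylor's formula now gives
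$$\Big|\int\Phi_0\,d(\nu-\nu')\Big|\le C\inf m .$$

It remains to show that
$$|\Psi(\tau)-\Psi(\tau')|\le C\big(m(\tau)+m(\tau')\big),\tag{9}$$
since integrating (9) against $\nu\otimes\nu'$ finishes the proof.

If $p(\tau),p(\tau')\le1/2$, then $\Psi=-\log(1-p)\in[0,2p]$ at both points, and (9) holds. Otherwise $m(\tau)+m(\tau')\ge1/2$. We have $|\Phi_0(\tau)-\Phi_0(\tau')|\le2$. By Jensen's inequality,
$$\Phi(\tau)-\Phi(\tau')\le\sum_z\pi_z(\tau)\big(h_z(\tau)-h_z(\tau')\big)\le2\sum_z\pi_z(\tau)\beta_z\le2+2m(\tau).$$
The same holds with $\tau$ and $\tau'$ exchanged, and (9) follows. ∎

### 6.2. The comparison

From now on the hypotheses of Theorem 2 hold. The symbol $L^{O(1)}$ denotes a quantity eventually bounded by a power of $L$ with an *absolute* exponent. Since $L\to\infty$, it absorbs constants depending on $K$. Note that $L^{O(1)}\sqrt\delta\to0$.

For $A$ of full rank and $y\in\Sigma$, define
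$$q_y(A)=\big(\delta^{-1}|Qy|^2,\ d\,|A^\dagger y|^2\big)\in\mathbb R^2 .$$
Let $\mathcal S\subset\Sigma\times\mathbb R^2$ be a deterministic closed set, which may depend on $N$. Let $\mathcal E(A,\eta)$ be the event that $A$ has full rank and $|q_y(A)-p|\le\eta$ for some $(y,p)\in\mathcal S$.

**Proposition 8.** Let $A$ and $A'$ be $N\times n$ matrices generated by two symmetric subgaussian laws of variance one. If the absolute constant $\kappa$ is large enough, then
$$\mathbb P\,\mathcal E(A,0)\le\mathbb P\,\mathcal E(A',L^{-2})+o(1).$$

*Proof.* **Step 1: linearization.** The following inverse exists exactly when $A$ has full rank:
$$R=\begin{pmatrix}\delta\,\mathrm{Id}&A/\sqrt N\\A^T/\sqrt N&0\end{pmatrix}^{-1}=\begin{pmatrix}\delta^{-1}Q&\sqrt N(A^\dagger)^T\\\sqrt NA^\dagger&-dG\end{pmatrix}.$$
Put $R_1=R$ and $R_2=\delta R^2$. Identify $\mathbb R^N$ with the first $N$ coordinates of $\mathbb R^{N+n}$, and label the columns of $A$ by $N+1,\dots,N+n$. Then
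$$q_y(A)=\big(\langle R_1y,y\rangle,\ \langle(R_2-R_1)y,y\rangle\big).$$

Let $\|M\|_{(d)}$ be the maximum of $\langle Mu,v\rangle$ over $d$-sparse unit vectors $u,v$. Splitting the coordinates into at most $3/\delta$ blocks of size at most $d$ gives
$$\|R\|\le3\delta^{-1}\|R\|_{(d)},\qquad\|R_2\|_{(d)}\le3\|R\|_{(d)}^2.\tag{10}$$

Call $A$ *regular* if it has full rank and $\|R\|_{(d)}\le L^2$. On the event of Proposition 3, every $k\times k$ submatrix of each of the four blocks of $R$ has norm at most $C$. For the semidefinite diagonal blocks, this follows from the bounds on their principal submatrices. Splitting $d$-sparse vectors into $O(L)$ pieces then gives $\|R\|_{(d)}\le CL$. Thus, for large $N$,
$$\mathbb P\{A\text{ is not regular}\}\le e^{-cd}.\tag{11}$$
This is uniform over centered laws of variance one with a common subgaussian bound.

Suppose that $A$ is regular and $\|A-\tilde A\|\le\delta^4\sqrt N$. By (10) and the Neumann series, $\tilde A$ has full rank and $\|R_l-\tilde R_l\|\le L^{O(1)}\delta^2$ for $l=1,2$. Also $\|R_l\|\le L^{O(1)}/\delta$. Therefore
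$$|q_y(A)-q_z(\tilde A)|\le L^{O(1)}\delta\qquad\text{for all }y,z\in\Sigma\text{ with }|y-z|\le\delta^2.\tag{12}$$

**Step 2: discretization and smoothing.** Let $\mathcal N\subset\Sigma$ be a $\delta^2$-net with
$$|\mathcal N|\le\binom Nd(3/\delta^2)^d\le e^{3dL}.$$
For $z\in\mathcal N$, let $\mathcal S_z$ be the set of $p$ such that $(y,p)\in\mathcal S$ for some $y$ with $|y-z|\le\delta^2$. By mollification, choose $\psi_z:\mathbb R^2\to[0,1]$ equal to $1$ within distance $L^{-2}/4$ of $\mathcal S_z$ and equal to $0$ at distance at least $L^{-2}/2$, with derivatives of order at most four bounded by $L^{O(1)}$.

Put $D=dL^2$ and
$$h_z(A)=D\,\psi_z(q_z(A)),\qquad F=D^{-1}\max_{z\in\mathcal N}h_z,\qquad\Phi=\log\sum_{z\in\mathcal N}e^{h_z}.$$
If $A$ does not have full rank, set $h_z(A)=0$. Then
$$0\le\Phi/D-F\le3/L.\tag{13}$$
By (12), if $A$ is regular and $\|A-\tilde A\|\le\delta^4\sqrt N$, then
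$$\mathbf 1_{\mathcal E(A,0)}\le F(\tilde A)\le\mathbf 1_{\mathcal E(A,L^{-2})}.\tag{14}$$

**Step 3: interpolation.** Let $\mu$ be the law of $\xi\mathbf 1_{|\xi|\le L/2}$, rescaled to variance one. Define $\mu'$ in the same way from the entries of $A'$. These laws are symmetric, uniformly subgaussian and supported in $[-L,L]$. In particular their first three moments agree. Let $A_\theta$ have independent entries with law $\mu_\theta=(1-\theta)\mu+\theta\mu'$, and put $\theta_0=\delta^{20}$.

Couple $A$ with $A_{\theta_0}$ as follows: truncate and rescale each entry, and then, with probability $\theta_0$, resample it from $\mu'$. The entries of $A-A_{\theta_0}$ are independent and centered, with fourth moment $O(e^{-cL^2}+\theta_0)=O(\delta^{20})$. By (F7) and Markov's inequality, $\|A-A_{\theta_0}\|\le\delta^4\sqrt N$ with probability $1-O(\delta)$. The same holds for $A'$ and $A_{1-\theta_0}$.

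By (11), (13) and (14), it now suffices to prove
$$\mathbb E\Phi(A_{\theta_0})-\mathbb E\Phi(A_{1-\theta_0})=o(D).\tag{15}$$
Let $A_\theta^{ij}(t)$ be $A_\theta$ with its $(i,j)$ entry replaced by $t$. Differentiating the product measure gives
$$\frac{d}{d\theta}\mathbb E\Phi(A_\theta)=\sum_{i,j}\mathbb E\int\Phi(A_\theta^{ij}(t))\,d(\mu'-\mu)(t).\tag{16}$$

**Step 4: one entry.** Fix $(i,j)$ and condition on the other entries. If $A_\theta^{ij}(t)$ is not regular for any $t\in[-L,L]$, then $A_\theta$ itself is not regular. By (11) and the bound $0\le\Phi\le2D$, these cases contribute at most $CN^2De^{-cd}$ to (16) in total.

Suppose instead that $A^{ij}_\theta(t_0)$ is regular for some $|t_0|\le L$. Let $\Delta=e_ie_j^T+e_je_i^T$. At $t_0$ we have $\|R(\Delta R)^r\|_{(d)}\le L^{2r+2}$ for all $r\ge0$, because $\Delta$ has norm one and involves only two coordinates. Since $L^3/\sqrt N\to0$, the Neumann series around $t_0$ converges. It shows that $R$ exists and
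$$\|R\|_{(d)}\le2L^2\tag{17}$$
for every $t\in[-L,L]$.

Write $t=L\tau$, and let primes denote derivatives in $\tau\in[-1,1]$. Then
$$R_1'=-\frac L{\sqrt N}R_1\Delta R_1,\qquad R_2'=-\frac L{\sqrt N}(R_1\Delta R_2+R_2\Delta R_1).\tag{18}$$
For $z\in\mathcal N$ and $1\le a\le N+n$, set
$$u_a=|(R_1z)_a|+|(R_2z)_a|,\qquad v_a=1+\sqrt d\,u_a .$$
These depend on $z$ and on the matrix. By (10) and (17), all $u_a$ and all entries of $R_1$ and $R_2$ are bounded by $L^{O(1)}$. By (18), each $v_a$ varies by at most $L^{O(1)}\sqrt\delta\le1$ as $\tau$ ranges over $[-1,1]$. Since $v_a\ge1$, it varies by a factor of at most $2$.

Iterating (18), each component of $q_z^{(r)}$, $r\le4$, is a bounded linear combination of terms
$$(L/\sqrt N)^r\langle R_{l_0}\Delta R_{l_1}\cdots\Delta R_{l_r}z,z\rangle,\qquad l_0,\dots,l_r\in\{1,2\}.$$
Hence
$$|q_z'|\le L^{O(1)}N^{-1/2}u_iu_j,\qquad|q_z^{(r)}|\le L^{O(1)}N^{-r/2}(u_i+u_j)^2\quad(1\le r\le4).$$

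Apply the chain rule to $h_z=D\psi_z(q_z)$. In each product of derivatives of $q_z$, keep these bounds for one factor and use $u_a\le L^{O(1)}$ in the others. Since $du_iu_j\le v_iv_j$ and $\sqrt d(u_i+u_j)\le v_iv_j$, we get
$$|h_z'|\le L^{O(1)}N^{-1/2}v_iv_j,\qquad|h_z^{(r)}|\le L^{O(1)}N^{-r/2}(v_iv_j)^2\quad(2\le r\le4).$$
As $v_iv_j\ge1$, Lemma 7 applies with $\beta_z=L^{C_1}v_iv_j/\sqrt N$ evaluated at $\tau=0$, where $C_1$ is an absolute constant.

At the cost of a constant factor, $v_iv_j$ may then be evaluated at the integration variable $\tau$ instead of at $0$. Moreover, $\mu+\mu'\le\mu_\theta/(\theta(1-\theta))$. Thus every term of (16) is bounded by an expectation over the same matrix $A_\theta$:
$$\Big|\frac d{d\theta}\mathbb E\Phi(A_\theta)\Big|\le CN^2De^{-cd}+\frac{L^{O(1)}}{\theta(1-\theta)}\,\mathbb E\Big[\mathbf 1_{\{\|R\|_{(d)}\le2L^2\}}\sum_z\pi_z\sum_{i,j}\omega\Big(\frac{v_iv_j}{\sqrt N}\Big)\Big].\tag{19}$$
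Here $R$, the $v_a$ and the weights $\pi_z=e^{h_z-\Phi}$ are all evaluated at $A_\theta$.

**Step 5: summing over the entries.** Fix $z$ and a matrix satisfying (17). Let $P$ be the set of indices of the $d$ largest $u_a$. By (10) and (17), $\sum_{a\in P}u_a^2\le L^{O(1)}$. Consequently
$$\sum_{a\in P}v_a^2\le L^{O(1)}d,\qquad v_a\le L^{O(1)}\quad(a\notin P).$$
Split the inner sum in (19) into three parts.

- Pairs with neither index in $P$ contribute at most $L^{O(1)}$, by $\omega(\beta)\le\beta^4$.
- Pairs with exactly one index in $P$ contribute at most $L^{O(1)}N^{-1}\sum_{a\in P}v_a^4\le L^{O(1)}d^2/N$, by the same bound.
- Pairs with both indices in $P$ contribute at most $N^{-1}(\sum_{a\in P}v_a^2)^2\le L^{O(1)}d^2/N$, by $\omega(\beta)\le\beta^2$.

Since $\sum_z\pi_z=1$, the expectation in (19) is at most $L^{O(1)}(1+d\delta)$. The integral of $1/(\theta(1-\theta))$ over $[\theta_0,1-\theta_0]$ is at most $40L$. Therefore
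$$D^{-1}\big|\mathbb E\Phi(A_{\theta_0})-\mathbb E\Phi(A_{1-\theta_0})\big|\le CN^2e^{-cd}+L^{O(1)}\big(d^{-1}+\delta\big).$$
We have $L\le\log(eN)$ and $d\ge(\log N)^\kappa$, so the right side tends to zero if $\kappa$ is a large enough absolute constant. This proves (15). ∎

### 6.3. Proof of Theorem 2

Let $A$ and $A'$ be as in Proposition 8. If $A$ has full rank, then $\rho(A)$ and $1/\alpha(A)$ are the maxima of the convex functions $|y|$ and $|A^\dagger y|$ on the polytope $\{y\in\operatorname{Im}A:\|y\|_1\le1\}$. Both maxima are attained at vertices.

Every vertex is $d$-sparse, an observation also used by Rudelson [R1]. Indeed, suppose that a point $y$ of the polytope has more than $d$ nonzero coordinates. Since $\operatorname{Im}A$ has codimension $d-1$, it contains some $z\ne0$ that is supported in $\operatorname{supp}y$ and orthogonal to $\operatorname{sign}y$. Then $y\pm\eta z$ lie in the polytope for small $\eta$, so $y$ is not a vertex.

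Fix $\gamma>0$. We will use the following consequence of Cauchy–Schwarz. If $y\in\Sigma$ and the first component of $q_y(A')$ is at most $L^{-2}$, then
$$|Q'y|\le\sqrt\delta/L,\qquad\|Q'y\|_1\le\sqrt d/L=o(\sqrt{d/L}).\tag{20}$$

**Comparison for $\rho$.** Let $r=\gamma\sqrt{2L/d}$ and
$$\mathcal S=\{(y,(0,b)):\ y\in\Sigma,\ \|y\|_1\le1/r,\ b\in\mathbb R\}.$$
If $A$ has full rank and $\rho(A)\ge r$, then $\mathcal E(A,0)$ holds, as one sees by normalizing a maximizing vertex. On $\mathcal E(A',L^{-2})$, (20) gives a vector $y-Q'y\in\operatorname{Im}A'$ with Euclidean norm $1-o(1)$ and $\ell_1$ norm at most $(1+o(1))/r$. By Proposition 8 and (11),
$$\mathbb P\{\rho(A)\ge r\}\le\mathbb P\{\rho(A')\ge(1-o(1))r\}+o(1).\tag{21}$$

**Comparison for $\alpha$.** Let $t=\gamma d/\sqrt{8L}$. By Theorem 1(b), there is $c_1>0$ such that $\rho(A)\le c_1^{-1}\sqrt{L/d}$ with probability $1-o(1)$. Take
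$$\mathcal S=\{(y,(0,b)):\ y\in\Sigma,\ \|y\|_1\ge c_1\sqrt{d/L},\ b\ge d\|y\|_1^2/t^2\}.$$
Outside an event of probability $o(1)$, the inequality $\alpha(A)\le t$ implies $\mathcal E(A,0)$, again by normalizing a maximizing vertex.

On $\mathcal E(A',L^{-2})$, take a witness $(y,(0,b))$ and put $x=(A')^\dagger y$. Then $A'x=y-Q'y$, so (20) gives $\|A'x\|_1\le(1+o(1))\|y\|_1$. Since $b\ge8c_1^2/\gamma^2$, we also have
$$d|x|^2\ge b-L^{-2}\ge(1-o(1))\,d\|y\|_1^2/t^2 .$$
Thus $\alpha(A')\le(1+o(1))t$. By Proposition 8,
$$\mathbb P\{\alpha(A)\le t\}\le\mathbb P\{\alpha(A')\le(1+o(1))t\}+o(1).\tag{22}$$

Apply (21) and (22) to the given matrix and to $\Gamma$, in both orders, for every fixed $\gamma\ne1$. Together with Section 5.3, they give
$$\alpha(A)\sqrt{8L}/d\to1,\qquad\rho(A)\sqrt{d/(2L)}\to1$$
in probability. Since $L\sim\log(1/\delta)$, this is Theorem 2. ∎

## References

[AFMS] S. Artstein-Avidan, O. Friedland, V. Milman, S. Sodin, *Polynomial bounds for large Bernoulli sections of $\ell_1^N$*, arXiv:math/0601369.

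[CRT] E. Candès, J. Romberg, T. Tao, *Stable signal recovery from incomplete and inaccurate measurements*, Comm. Pure Appl. Math. 59 (2006).

[Ch] S. Chatterjee, *A simple invariance theorem*, arXiv:math/0508213.

[EYY] L. Erdős, H.-T. Yau, J. Yin, *Bulk universality for generalized Wigner matrices*, Probab. Theory Related Fields 154 (2012).

[GG] A. Garnaev, E. Gluskin, *The widths of a Euclidean ball*, Dokl. Akad. Nauk SSSR 277 (1984).

[Go] Y. Gordon, *Some inequalities for Gaussian processes and applications*, Israel J. Math. 50 (1985).

[JS] W. B. Johnson, G. Schechtman, *Very tight embeddings of subspaces of $L_p$, $1\le p<2$, into $\ell_p^n$*, Geom. Funct. Anal. 13 (2003).

[Ka] B. Kashin, *Diameters of some finite-dimensional sets and classes of smooth functions*, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).

[La] R. Latała, *Some estimates of norms of random matrices*, Proc. Amer. Math. Soc. 133 (2005).

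[LPRTV] A. Litvak, A. Pajor, M. Rudelson, N. Tomczak-Jaegermann, R. Vershynin, *Euclidean embeddings in spaces of finite volume ratio via random matrices*, J. Reine Angew. Math. 589 (2005).

[MPT] S. Mendelson, A. Pajor, N. Tomczak-Jaegermann, *Reconstruction and subgaussian operators*, arXiv:math/0506239.

[OT] S. Oymak, J. Tropp, *Universality laws for randomized dimension reduction, with applications*, arXiv:1511.09433.

[R1] M. Rudelson, *Lower estimates for the singular values of random matrices*, C. R. Math. Acad. Sci. Paris 342 (2006).

[R2] M. Rudelson, *Recent developments in non-asymptotic theory of random matrices*, arXiv:1301.2382.

[RV1] M. Rudelson, R. Vershynin, *The smallest singular value of a random rectangular matrix*, Comm. Pure Appl. Math. 62 (2009), Theorem 1.1; arXiv:0802.3956.

[RV2] M. Rudelson, R. Vershynin, *Non-asymptotic theory of random matrices: extreme singular values*, Proc. ICM 2010; arXiv:1003.2990.

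[RV3] M. Rudelson, R. Vershynin, *Hanson–Wright inequality and sub-gaussian concentration*, Electron. Commun. Probab. 18 (2013).

[Si] J. Silverstein, *The smallest eigenvalue of a large dimensional Wishart matrix*, Ann. Probab. 13 (1985).

[TV] T. Tao, V. Vu, *Random matrices: the distribution of the smallest singular values*, Geom. Funct. Anal. 20 (2010).
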